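# The Complexity of Fairly and Efficiently Allocating Chores

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every instance of indivisible chores with additive costs has an allocation that is envy-free up to one item (EF1) and Pareto optimal (PO). For bivalued costs, one can be found in polynomial time. Whether this is possible for all additive costs has remained open. We show that it is not, unless PPAD can be solved in polynomial time. The problem is PPAD-hard even if the whole instance uses at most 13 distinct costs, all of them polynomially bounded integers, and even if EF1 is relaxed to EF$k$ for any fixed $k$. Conversely, finding an EF1 and fractionally Pareto optimal allocation is in PPAD, and is therefore PPAD-complete.

We also extend the polynomial-time result for bivalued costs to chores of arbitrary sizes, where each agent performs each chore at one of two rates.

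## 1 Introduction

Suppose that indivisible chores are to be divided among agents with additive costs. Two standard requirements are that no agent envies another after dropping one of her own chores (EF1), and that no reallocation helps someone without hurting someone else (PO).

Ebadian, Peters, and Shah [2022], and independently Garg, Murhekar, and Qin [2022], showed that both requirements can be met in polynomial time when costs are *bivalued*, that is, all in $\{1,p\}$. Mahara [2026] later proved that for all additive costs there is an allocation that is EF1 and fractionally Pareto optimal (fPO), a stronger property than PO. His proof uses a fixed point theorem. Whether the polynomial-time result also extends to all additive costs is listed as open by Murhekar [2026] and Teh [2026]. We extend it to a larger class, and then determine the complexity of the general problem.

### 1.1 Two-Rate Costs

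Bivalued costs treat all chores as equally large. In a *two-rate* instance, each chore $j$ has an arbitrary size $s(j)$. It costs $s(j)$ to agents who find it easy and $p\,s(j)$ to the others. Unit sizes give bivalued costs.

**Theorem 1.** *For two-rate costs, an EF1 and fPO allocation can be computed in polynomial time.*

The sizes and $p$ may be written in binary, and the theorem also holds with unequal entitlements.

### 1.2 General Additive Costs

Our main result is that no such algorithm exists in general, unless PPAD can be solved in polynomial time.

**Theorem 2.** *For every fixed $k\ge1$, finding an EF$k$ and PO allocation of chores is PPAD-hard. This holds even if all costs are positive integers bounded by a polynomial in the numbers of agents and chores, the instance has at most 13 distinct costs, and each agent has at most five.*

**Theorem 3.** *Finding an EF1 and fPO allocation of chores with additive costs is in PPAD.*

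Hence finding an EF1 and fPO allocation is PPAD-complete. An EF1 and PO allocation can be found in polynomial time if and only if every problem in PPAD can be solved in polynomial time.

Theorem 2 also separates chores from goods. For goods, an EF1 and PO allocation can be found in pseudo-polynomial time [Barman et al. 2018], and in polynomial time if each agent has a constant number of distinct values [Garg and Murhekar 2021]. For chores, each of these tasks is PPAD-hard.

### 1.3 Related Work

**Tractable cases.** Besides bivalued costs, polynomial-time algorithms are known for two types of chores [Aziz et al. 2023], three types of agents [Garg et al. 2024], a constant number of agents [Mahara 2026], and a constant number of chores more than agents [Teh 2026]. Wu et al. [2023] handle bivalued costs with entitlements. Theorem 1 keeps the plan of the bivalued algorithms, which lower the prices of one group of agents at a time. The groups have to be constructed and analyzed differently when sizes are arbitrary.

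**Hardness.** Earlier hardness results concern other problems. Deciding whether an EF1 and PO allocation exists is NP-hard with prescribed bundle sizes [Teh 2026] or non-additive costs [Chandramouleeswaran and Nimbhorkar 2026]. Finding a *contiguous* EF1 allocation is PPAD-complete [Kawase et al. 2026]. For divisible chores, competitive equilibrium is CLS-complete [Liu et al. 2026] but has an FPTAS [Boodaghians et al. 2022].

**Techniques.** We reduce from the threshold games of Papadimitriou and Peng [2021], as Chen et al. [2022] did for the Hylland–Zeckhauser scheme. Our "probe" agents turn envy constraints into information about prices, a role played by the interpolating agents of Tröbst and Vazirani [2024] in matching markets. Theorem 3 uses the rounding of Shmoys and Tardos [1993], whose connection with EF1 was exploited by Feng and Li [2024]. It gives another proof of Mahara's existence theorem.

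## 2 Preliminaries

**Instances.** There are agents $\mathcal N=[n]$ and a set $\mathcal M$ of $m$ chores. Agent $i$ has a rational cost $c_i(j)$ for chore $j$, and $c_i(S)=\sum_{j\in S}c_i(j)$. We assume that costs are positive. A chore that is free for some agent can be given to her at the end without affecting EF1 or fPO. For an additive function $f$, let $\hat f(S)=f(S)-\max_{j\in S}f(j)$, with $\hat f(\emptyset)=0$.

**Allocations.** An allocation $x=(x_1,\dots,x_n)$ is a partition of $\mathcal M$. A partial allocation may leave chores unassigned.

**Definition 2.1 (Fairness).** An allocation $x$ is *EF$k$* if for all agents $i,l$ there is $S\subseteq x_i$ with $|S|\le k$ and $c_i(x_i\setminus S)\le c_i(x_l)$.

**Definition 2.2 (Efficiency).** An allocation is *PO* if no allocation lowers some agent's cost without raising another's. It is *fPO* if no fractional allocation does so.

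## 3 EF1 + PO for Two-Rate Chores

In this section we prove Theorem 1. Let $E_i$ be the set of chores that are easy for $i$, and let $E(A)=\bigcup_{i\in A}E_i$. If a chore is easy for nobody, we multiply its size by $p$ and declare it easy for everybody. We then scale the sizes to integers. A partial allocation $z$ is *easy* if $z_i\subseteq E_i$ for all $i$.

### 3.1 Fisher Markets

Positive weights $w_i$ define prices $\pi(j)=\min_i w_ic_i(j)$. An allocation $x$ is an *equilibrium* if $w_ic_i(j)=\pi(j)$ whenever $j\in x_i$. The following certificate is standard [Barman et al. 2018; Ebadian et al. 2022].

**Lemma 3.1.** *Every equilibrium $x$ is fPO. If some $T$ satisfies $\hat\pi(x_i)\le T\le\pi(x_i)$ for all $i$, then $x$ is also EF1.*

*Proof.* An equilibrium minimizes $\sum_iw_ic_i(x_i)$ over fractional allocations. Moreover, $w_i\hat c_i(x_i)=\hat\pi(x_i)\le\pi(x_l)\le w_ic_i(x_l)$. ∎

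The two inequalities can be obtained separately, in the spirit of the Mendelsohn–Dulmage theorem on matchings.

**Lemma 3.2 (Merging).** *Let $x$ be an allocation and $y$ a partial allocation with $\hat\pi(x_i)\le T\le\pi(y_i)$ for all $i$. In polynomial time we can find an allocation $z$ with $z_i\subseteq x_i\cup y_i$ and $\hat\pi(z_i)\le T\le\pi(z_i)$ for all $i$.*

*Proof.* Start with $z=x$. While some agent has $\pi(z_i)<T$, move a chore of $y_i\setminus z_i$ to her. This preserves $\hat\pi\le T$ for everyone, and each chore moves at most once. ∎

### 3.2 Layers

**Lemma 3.3 (Splitting).** *Let $S$ be a set of agents, $I\subseteq E(S)$, and $T\ge0$. In polynomial time we can find $A\subseteq S$ and an easy partial allocation $z$ of $I$ to $S$ such that*

1. *the agents of $A$ together hold exactly $I\cap E(A)$, and $\hat s(z_i)\le T$ for $i\in A$;*
2. *$s(z_i)>T$ for $i\in S\setminus A$.*

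*Proof.* We use distance labels, as in augmenting path algorithms for flows. Start with all chores unassigned. An unassigned chore has distance $0$, and an assigned chore has the distance of its holder. The distance of agent $i$ is one more than the least distance of a chore in $E_i\cap I$. These are shortest-path distances and may be infinite.

While some agent $i$ with $s(z_i)\le T$ has finite distance $d$, give her a chore of $E_i\cap I$ at distance $d-1$. This preserves $\hat s\le T$ for everyone. The chore moves to a holder of larger distance, so the old distances remain lower bounds for the new ones. Thus no distance decreases, and the distance of the moved chore increases. There are therefore at most $nm$ moves. At the end, let $A$ be the set of agents at infinite distance. ∎

**Lemma 3.4.** *In polynomial time we can find a partition $A_1,\dots,A_\ell$ of $\mathcal N$ into nonempty sets, integers $0\le\tau_1<\dots<\tau_\ell$, and an easy allocation $z$ with the following properties. For each $t$, the agents of $L_t=A_1\cup\dots\cup A_t$ together hold exactly $E(L_t)$, and $\hat s(z_i)\le\tau_t\le s(z_i)$ for all $i\in A_t$.*

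*Proof.* We use recursion. A call receives agents $S$, chores $I$, and integers $a\le b$. It also receives an easy allocation $x$ of $I$ with $\hat s(x_i)\le b$, and an easy partial allocation $y$ of $I$ with $s(y_i)\ge a$, for all $i\in S$. The first call has $S=\mathcal N$, $I=\mathcal M$, $a=0$, and $b=s(\mathcal M)$.

If $a=b$, then Lemma 3.2 makes $S$ a single layer with level $a$. Otherwise, apply Lemma 3.3 with $T=\lfloor(a+b)/2\rfloor$ to obtain $A$ and $z'$. Make the following two calls, skipping any that has no agents.

- The first has agents $A$, chores $I\cap E(A)$, and bounds $a,T$. Its two allocations are the restrictions of $z'$ and $y$ to $A$.
- The second has agents $S\setminus A$, chores $I\setminus E(A)$, and bounds $T+1,b$. Its two allocations are the restrictions of $x$ and $z'$ to these chores, which are easy only for agents outside $A$.

List the layers of the first call before those of the second. The recursion has depth $O(1+\log s(\mathcal M))$, with at most $n$ calls at each depth. ∎

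### 3.3 Algorithm

For $t\in[\ell]$, give weight $1/p$ to the agents of $L_t$ and weight $1$ to the others. The resulting price $\pi_t(j)$ is $s(j)/p$ for $j\in E(L_t)$ and $s(j)$ otherwise.

Call an allocation *$t$-admissible* if every chore either has the same holder as in $z$, or lies outside $E(L_t)$ and is held by an agent of $L_t$. Such an allocation is an equilibrium for these weights. Merging two $t$-admissible allocations gives a $t$-admissible allocation.

**Algorithm 1.** Compute the layers and $z$, and set $y=z$. For $t=1,\dots,\ell$:

1. Set $x=z$. Let $\alpha=\max_{i\notin L_t}\hat\pi_t(x_i)$, or $0$ if $t=\ell$. Let $\beta=\min_{i\in L_t}\pi_t(x_i)$.
2. While $\alpha>\beta$, move a chore from an agent outside $L_t$ attaining $\alpha$ to an agent of $L_t$ attaining $\beta$, and update both numbers.
3. Let $T=\max(\alpha,\beta')$, where $\beta'$ is the value of $\beta$ just before the last move, or $0$ if there was no move.
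4. If $T\le\tau_t/p$, merge $x$ and $y$ at level $\tau_t/p$ with prices $\pi_t$, and return the result.
5. If $T\le\tau_{t+1}$, return $x$. Otherwise set $y=x$.

*Proof of Theorem 1.* We maintain that at the start of round $t$, the allocation $y$ is $t$-admissible and $\pi_t(y_i)\ge\tau_t/p$ for all $i$. This holds for $t=1$.

In Step 2 each chore moves at most once, $x$ stays $t$-admissible, $\alpha$ never increases, and $\beta$ never decreases. If there was a move, let $\alpha'>\beta'$ be the value of $\alpha$ just before the last one. Then $T\le\alpha'$. Every donor retains price at least $\alpha'$, and every recipient has $\hat\pi_t\le\beta'$. In all cases $T\le\beta$. Consequently:

- agents outside $L_t$, and all recipients, have $\hat\pi_t(x_i)\le T$;
- agents in $L_t$, and all donors, have $\pi_t(x_i)\ge T$.

An agent of $L_t$ who received nothing has $\hat\pi_t(x_i)\le\tau_t/p$. An agent outside $L_t$ who donated nothing has $\pi_t(x_i)\ge\tau_{t+1}$.

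If $T\le\tau_t/p$, then everyone has $\hat\pi_t(x_i)\le\tau_t/p$, so Step 4 is correct by Lemmas 3.2 and 3.1. If $\tau_t/p<T\le\tau_{t+1}$, then $x$ satisfies Lemma 3.1 at level $T$.

Finally, suppose that $T>\tau_{t+1}$. Each donor had $\hat\pi_t\ge T$ when she donated, so no agent of $A_{t+1}$ is a donor. Hence $x$ is $(t+1)$-admissible. Everyone has $\pi_t(x_i)\ge\tau_{t+1}$, and $\pi_{t+1}\ge\pi_t/p$, so the invariant is preserved. In round $\ell$ we have $T=0$, and the algorithm stops. ∎

With entitlements $\omega_i$, divide the size and price of agent $i$'s bundle by $\omega_i$ throughout. Scale so that all $s(j)/\omega_i$ are integers, and begin the recursion with $b=\max_i s(\mathcal M)/\omega_i$. The same proof gives fPO together with weighted EF1, that is, $\hat c_i(x_i)/\omega_i\le c_i(x_l)/\omega_l$.

## 4 PPAD-Hardness for Additive Chores

In this section we prove Theorem 2. In our instances the agents have almost identical costs, and most chores are tiny. Agents are grouped into *nodes*, and the slight excess workload at a node is a real variable, its *level*. A *link* between two nodes takes work from one or the other, depending on their levels.

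The difficulty is to make influence along a link flow in one direction. We build each link from an exact cover instance whose solutions encode solutions of the problem we are reducing from. A link can take all its work from its head only by finding an exact cover. Otherwise it always takes a little work from its tail too, so its effect on the tail varies less than its effect on the head. Long chains of links amplify this small asymmetry.

### 4.1 Threshold Games and Exact Covers

A *threshold game* has players $[N]$ and sets $\Gamma(i)\subseteq[N]$. A vector $y\in[0,1]^N$ is an *$\varepsilon$-equilibrium* if, for every $i$,

$$
\sum_{l\in\Gamma(i)}y_l>\tfrac12+\varepsilon\ \Rightarrow\ y_i\le\varepsilon,
\qquad
\sum_{l\in\Gamma(i)}y_l<\tfrac12-\varepsilon\ \Rightarrow\ y_i\ge1-\varepsilon .
$$

Finding one is PPAD-hard for every $\varepsilon<1/6$ [Deligkas et al. 2024, Section 4.3]. Fix such a game, $\varepsilon=1/10$, and $h=1/(90N)$.

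An exact equilibrium exists by Kakutani's theorem, and rounding it gives an $\varepsilon$-equilibrium with entries in $h\mathbb Z$. Being such a vector can be checked in polynomial time. Apply the Cook–Levin theorem and the standard reductions to Exact Cover by 3-Sets [Garey and Johnson 1979], all of which map solutions back. In polynomial time we obtain $r$ triples over a set of $3q$ elements such that

- an exact cover exists, and
- any exact cover can be converted to an $\varepsilon$-equilibrium in polynomial time.

Set

$$K=40kN/h,\qquad G=\frac1{2Kr},\qquad \gamma=\frac{G}{4r}.$$

Then $1/\gamma$ is an integer and $\gamma\le h/(320N)$.

### 4.2 Networks

A *network* is a directed graph with a tolerance $\eta>0$. Each link $e=(u,v)$ has tail $u$, head $v$, a positive integer *strength* $w_e$, and an *offset* $\theta_e\in\{-h,0,h\}$. Each node $v$ has parameters $\kappa_v$ and $b_v$. Let $w(v)$ be the total strength of the links entering $v$.

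Given real levels $\lambda_v$, say that $v$ is *within $d$ of the top* if $\lambda_v\ge\lambda_{\max}-d$, and *within $d$ of the bottom* if $\lambda_v\le\lambda_{\min}+d$.

**Definition 4.1.** A *state* consists of levels $\lambda_v$ and numbers $f_e\in[0,1]$ and $g_e\in[\gamma,1]$ such that, with

$$X_v=\kappa_v\lambda_v+\sum_{e\text{ entering }v}w_ef_e+\sum_{e\text{ leaving }v}w_eg_e-b_v,$$

the following hold.

- **(S1)** For $e=(u,v)$, we have $f_e=1$ if $\lambda_v\le\lambda_u+\theta_e-\eta$, and $f_e=0$ if $\lambda_v\ge\lambda_u+\theta_e+\eta$.
- **(S2)** $\lambda_{\max}-\lambda_{\min}\le21$.
- **(S3)** $X_v\ge-\gamma w(v)/5$ if $v$ is within 19 of the top, and $X_v\le\gamma w(v)/5$ if $v$ is within 19 of the bottom.

We now build a network from the game. Let

$$W=4N(N+1)/h+2N,\qquad B=2W/\gamma,\qquad L=30NB/h,\qquad \eta=h/L.$$

The network has *hubs* $0,1,\dots,N$, joined by $W$ *wires*.

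A wire has a strength between $B$ and $L$ and an offset $\theta\in h\mathbb Z\cap[-2,2]$. It is a path of $L$ links through new nodes called *relays*, and its two end hubs may coincide. Its first $|\theta|/h$ links have offset $h\operatorname{sgn}\theta$, and the others have offset $0$. Link strengths start at $2/\gamma$, rise by $0$ or $1$ at each step, and end at the strength of the wire. A relay with entering link $e$ and leaving link $e'$ has $\kappa=0$ and $b=w_{e'}+\gamma w_e/4$.

Put $\Gamma(0)=\emptyset$. For a hub $i$ and $l\in[N]$, let $\tau(i,l)=0$ if $l\in\Gamma(i)$, and $\tau(i,l)=l$ otherwise. There are two kinds of wires.

- For each hub $i$, each $l\in[N]$, and each $\theta\in h\mathbb Z\cap(-2,2]$, a wire runs from $\tau(i,l)$ to $i$ with offset $\theta$ and strength $B$.
- For each hub $i\ge1$, two *bounding wires* run from $0$ to $i$. They have offsets $0$ and $1$, and strength $30NB/h$.

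Every hub has $\kappa_i=NB/h$. We set $b_0=2NB/h$, and $b_i=(32N-\frac12)B/h$ for $i\ge1$.

**Lemma 4.2.** *In any state, let $y_i$ be the point of $[0,1]$ nearest to $\lambda_i-\lambda_0$. Then $y$ is an $\varepsilon$-equilibrium.*

*Proof.* *Relays.* Consider a relay with links $e,e'$. If $f_e=0$, then $X\le-\gamma w_e/4$. If $f_e=1$, then

$$X\ge w_e-(1-\gamma)w_{e'}-\gamma w_e/4\ge-1+3\gamma w_e/4\ge\gamma w_e/4 .$$

By (S3), a relay within 19 of the top has $f_e>0$, and a relay within 19 of the bottom has $f_e<1$.

*Wires.* Let $e$ be a link with head $v$ on a wire that starts at hub $u$. Let $\Theta$ be the sum of the offsets on that wire up to and including $e$. We claim:

$$
\begin{aligned}
&\text{if $v$ is within 10 of the top and } f_e>0,\text{ then }\lambda_v<\lambda_u+\Theta+h;\\
&\text{if $v$ is within 10 of the bottom and } f_e<1,\text{ then }\lambda_v>\lambda_u+\Theta-h.
\end{aligned}\tag{1}
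$$

For the first statement, walk backwards from $v$. By (S1), crossing a link $e'$ with $f_{e'}>0$ lowers the level by less than $\theta_{e'}+\eta$. The total drop is always less than $2+L\eta<3$. So every relay we reach is within 13 of the top, and its entering link again has $f>0$. Summing along the walk proves the statement. The second statement is symmetric.

In particular, some hub is within 3 of the top, and some hub is within 3 of the bottom.

*Hubs.* Write $f$ of a wire for $f$ of its last link. Let $\phi_{il}\in[-2,2]$ be $h\sum f-2$, where the sum is over the $4/h$ wires created for $(i,l)$. For $i\ge1$, let $\beta_i\in[-1,1]$ be the sum of $f$ over the two bounding wires, minus $1$. Define

$$Y_0=N\lambda_0+\sum_l\phi_{0l},\qquad Y_i=N\lambda_i+\sum_l\phi_{il}+\tfrac12+30N\beta_i\quad(i\ge1).$$

The links leaving a hub have total strength at most $2W/\gamma=B$, so $|(h/B)X_i-Y_i|\le h$. Also $(h/B)\gamma w(i)/5\le64N\gamma/5\le h$. Hence $Y_i\ge-2h$ for hubs within 19 of the top, and $Y_i\le2h$ for hubs within 19 of the bottom.

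*The levels are close together.* We first show that $\lambda_{\max}\ge-3$. If hub $0$ is within 10 of the top, then $Y_0\ge-2h$ gives $\lambda_0\ge-3$. Otherwise, a hub $i$ within 3 of the top has $\lambda_i>\lambda_0+7$. Then $\beta_i=-1$ by (1), and $Y_i\ge-2h$ gives $\lambda_i>0$. In the same way, $\lambda_{\min}\le3$. By (S2), every level has absolute value at most 24, so

$$|Y_i-30N\beta_i|\le26N+\tfrac12\qquad(i\ge1).$$

Therefore a hub $i\ge1$ within 10 of the top has $\beta_i>-1$, and (1) gives $\lambda_i<\lambda_0+1+h$. Likewise, a hub $i\ge1$ within 10 of the bottom has $\beta_i<1$ and $\lambda_i>\lambda_0-h$. It follows that $\lambda_{\max}\le\lambda_0+4+h$ and $\lambda_{\min}\ge\lambda_0-3-h$. So every node is within 10 of both the top and the bottom.

*Decoding.* We now have $|Y_i|\le2h$ and $\lambda_i-\lambda_0\in[-h,1+h]$ for every hub. Counting offsets and using (1),

$$|\phi_{il}-(\lambda_{\tau(i,l)}-\lambda_i)|\le2h .$$

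Substitute this into $Y_i$ and $Y_0$, and subtract. Since $\sum_l(\lambda_{\tau(i,l)}-\lambda_l)=-\sum_{l\in\Gamma(i)}(\lambda_l-\lambda_0)$, we obtain

$$\Big|\tfrac12+30N\beta_i-\sum_{l\in\Gamma(i)}y_l\Big|\le4h+4Nh+Nh\le\varepsilon .$$

If the sum exceeds $\frac12+\varepsilon$, then $\beta_i>0$. Both bounding wires then have $f>0$, and (1) gives $y_i\le h$. If the sum is less than $\frac12-\varepsilon$, then both have $f<1$, and (1) gives $y_i\ge1-h$. ∎

### 4.3 The Chore Division Instance

Let $Z$ be a large integer and $\delta=Z^{-2}$. Chores have sizes $s(j)$, and costs have the form

$$c_i(j)=s(j)\,\bigl(1+\delta a_i(j)\bigr).$$

We call $a_i(j)$ the *surcharge*. There are two kinds of chores: *grains* of size $\sigma$, specified below, and *blocks* of size $G$. The grains are partitioned into sets $D_v$, one for each node. There are four kinds of agents.

**Probes.** For each ordered pair $(u,v)$ of distinct nodes and each

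$$\rho\in\{\eta/2-h,\ \eta/2,\ \eta/2+h,\ -19.5\},$$

there are $100r/\eta$ probes of type $(u,v,\rho)$. Let $P$ be the total number of probes, and set $J=40P/\gamma$ and $\mu=JKr$.

**Residents.** Node $v$ has $R_v$ residents, where $R_v=\mu\kappa_v/\delta$ for a hub and $R_v=Z$ for a relay.

**Keepers and workers.** A link $e=(u,v)$ has $Jw_e$ keepers, and each keeper has $K$ *gadgets*. A gadget has

- $r$ workers, one for each triple;
- $r-q$ blocks;
- for each worker, a *base*, which is a subset of $D_v$ of size $1-G$;
- for each of the $3q$ elements, a *pile*, which is a subset of $D_v$ of size $G/3$.

All bases and piles, over all gadgets, are disjoint. The chores *designated* for a worker are her base, the three piles of her triple, and the blocks of her gadget. The bases, piles, and blocks of a gadget have total size $r$. The blocks in a keeper's $K$ gadgets have total size at most $1/2$.

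The surcharges are as follows.

| Agent | Special surcharges | Other grains | Other blocks |
|---|---|---|---|
| resident of $v$ | $0$ on $D_v$ | 20 | 200 |
| probe $(u,v,\rho)$ | $0$ on $D_u$; $\rho$ on $D_v$ | 100 | 200 |
| keeper of $e=(u,v)$ | $0$ on $D_v$ and on her gadgets' blocks | 100 | 200 |
| worker of $e=(u,v)$ | $0$ on $D_u$; $-\theta_e$ on her designated chores | 100 | 200 |

The *chores at $v$* are the grains of $D_v$ and the blocks of the links entering $v$. We choose the number of grains in $D_v$ so that the chores at $v$ have total size

$$R_v+Jw(v)+\mu b_v.\tag{2}$$

Finally, let $\sigma=\gamma/(12nZ^4)$, where $n$ is the number of agents. All sizes specified above are multiples of $\sigma$, and $n\sigma\le\delta^2$.

We write $O^*(t)$ for a quantity whose absolute value is at most $t$ times a fixed polynomial in $N,r,k$ that does not depend on $Z$. The numbers of nodes, blocks, and non-residents are $O^*(1)$, and so are $1/\eta$, $1/G$, and $\delta R_v$. We take $Z$ to be a polynomial large enough for the finitely many estimates below. In particular, $D_v$ has room for its bases and piles.

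The instance has polynomial size. Multiplying all costs by $2/(\sigma\delta\eta)$ makes them polynomially bounded positive integers. There are at most nine surcharges on grains and four on blocks, giving at most 13 distinct costs. Each agent has at most five.

### 4.4 From Allocations to States

Fix an EF$k$ and PO allocation $x$.

**Lemma 4.3.** *Every bundle has size between $1-O^*(\delta)$ and $1+kG+O^*(\delta)$. The grains in any bundle have total size at most $1+O^*(\delta)$.*

*Proof.* Let $s_0$ be the least size of a bundle. By EF$k$, deleting at most $k$ chores from any bundle leaves size at most $(1+500\delta)s_0$. By (2), the total size is $n+O^*(1)$, and $n\ge1/\delta$. Thus $s_0\le1+O^*(\delta)$, which gives both upper bounds.

Over all bundles, the deleted chores have size at most $nk\sigma+O^*(1)=O^*(1)$. Hence $n(1+500\delta)s_0\ge n-O^*(1)$, which gives the lower bound. ∎

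A block is *misplaced* if its holder is neither its keeper nor a worker of its gadget. An *exchange* is an allocation $x'$ such that

- $s(x'_i)=s(x_i)$ for all $i$,
- no block is misplaced in $x'$, and
- the chores that change hands have total size $O^*(1)$.

Its *saving* is $\delta^{-1}\sum_i(c_i(x_i)-c_i(x'_i))$. This is the decrease in the total surcharge, weighted by size. The next lemma says that grains can serve as money, and it is our main use of PO.

**Lemma 4.4.** *Every exchange has saving at most $O^*(\delta)$.*

*Proof.* Let $S>0$ be the saving and let $d_i=c_i(x'_i)-c_i(x_i)$. Since sizes are preserved, $\sum_i|d_i|=O^*(\delta)$.

An agent with $d_i>0$ can bring her cost down to at most $c_i(x_i)$ by releasing grains of size at most $d_i/(1-200\delta)+\sigma$. She has enough grains, because her blocks in $x'$ have size at most $1/2$. An agent with $d_i<0$ can accept arbitrary grains of total size at least $|d_i|/(1+200\delta)-\sigma$ and remain strictly better off than in $x$.

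The total size that can be accepted, minus the total size released, is at least $\delta S-O^*(\delta^2)-n\sigma$. If this were positive, we would have a Pareto improvement. ∎

**Lemma 4.5.** *No block is misplaced in $x$.*

*Proof.* Suppose that the misplaced blocks have total size $t\ge G$. Return them to their keepers. Restore all bundle sizes by moving grains from the keepers whose bundles grew to the agents whose bundles shrank. This is possible because a keeper now holds blocks of size at most $1/2$. Grains of size at most $t$ move, and the surcharge on each rises by at most 100. This exchange saves at least $200t-100t\ge100G$, contradicting Lemma 4.4. ∎

Residents and probes therefore hold only grains. If $i$ is one of them, EF$k$ gives

$$c_i(x_i)\le c_i(x_l)+2k\sigma\quad\text{for all }l.\tag{3}$$

Let $\mathrm{in}_v$ be the size of the grains outside $D_v$ held by residents of $v$. Let $\mathrm{out}_v$ be the size of the grains of $D_v$ held by residents of other nodes.

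**Lemma 4.6.** *Each node $v$ has a resident $i_v$ whose grains outside $D_v$ have size $O^*(1/Z)$.*

*Proof.* Define a flow on the nodes by sending, from $u$ to $v\ne u$, the size of the grains of $D_u$ held by residents of $v$. Its support is acyclic. Indeed, along a cycle, one resident of each node could trade a foreign grain for a grain of her own node, and all would gain.

The residents of $v$ hold total size $R_v+O^*(1)$ by Lemma 4.3. By (2), the grains of $D_v$ held by residents of all nodes also have size $R_v+O^*(1)$. So $\mathrm{in}_v-\mathrm{out}_v=O^*(1)$ for every $v$. Decomposing the acyclic flow into paths gives $\mathrm{in}_v=O^*(1)$. Now average over the $R_v\ge Z$ residents. ∎

Let $i_v$ be a resident of $v$ with the fewest grains outside $D_v$, and define the level $\lambda_v$ by

$$c_{i_v}(x_{i_v})=1+\delta\lambda_v .$$

By Lemma 4.3, $\lambda_v=O^*(1)$. By (3), every resident of $v$ has cost within $2k\sigma$ of $1+\delta\lambda_v$. If an agent $i$ has surcharge $\rho$ on all of $D_v$, Lemma 4.6 gives

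$$c_i(x_{i_v})=1+\delta\bigl(\lambda_v+\rho+O^*(1/Z)\bigr).\tag{4}$$

Applying (3) and (4) to $i=i_u$ gives $\lambda_u\le\lambda_v+20+O^*(1/Z)$. This proves (S2).

**Lemma 4.7.** *If $\lambda_v+\rho\le\lambda_u-\eta/2$, then the probes of type $(u,v,\rho)$ together hold grains of $D_v$ of size at least $r$.*

*Proof.* Let $i$ be such a probe, and let $t=s(x_i\cap D_v)$. On grains outside $D_v$, her surcharge is at least that of $i_u$. On $D_v$, it is lower by less than 40. Using (3) twice and then (4),

$$
\begin{aligned}
1+\delta\lambda_u&\le c_{i_u}(x_i)+2k\sigma\le c_i(x_i)+40\delta t+2k\sigma\\
&\le1+\delta\bigl(\lambda_v+\rho+40t+O^*(1/Z)\bigr).
\end{aligned}
$$

Thus $t\ge\eta/100$, and there are $100r/\eta$ such probes. ∎

Call a grain *stray* if it is held by a keeper or worker whose surcharge on it is 100.

**Lemma 4.8.** *(a) The stray grains have total size $O^*(\delta)$. (b) If $u\ne v$ and $\lambda_u\le\lambda_v+19$, then the residents of $u$ hold grains of $D_v$ of total size $O^*(\delta)$.*

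*Proof.* (a) Each keeper or worker has surcharge $0$ on some set $D_u$. If she holds stray grains of size at least $t$, where $t\le1/2$, she can swap them with $i_u$ for grains of $D_u$. This saves $80t$. Apply Lemma 4.4 and sum over the $O^*(1)$ keepers and workers.

(b) By Lemma 4.7, the probes of type $(v,u,-19.5)$ hold size at least $1$ from $D_u$. Swapping size $t\le1$ of these grains for grains of $D_v$ held by residents of $u$ saves $20t-19.5t$. Apply Lemma 4.4. ∎

Consider a gadget of a link $e=(u,v)$. Let $H\le r$ be the total size of the chores that its workers hold and that are designated for their holders. Let $T$ be the total size of the grains of $D_u$ that its workers hold. The gadget is *solved* if the triples of the workers who hold no block form an exact cover.

**Lemma 4.9.** *Every gadget of a link $e=(u,v)$ satisfies the following.*

1. *$T\le r+O^*(\delta)$. If the gadget is not solved, then $T\ge G/4$.*
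2. *If $\lambda_v\ge\lambda_u+\theta_e+\eta$, then $H=O^*(\delta)$.*
3. *If $\lambda_v\le\lambda_u+\theta_e-\eta$, then $H=r-O^*(\delta)$.*

*Proof.* (1) The upper bound follows from Lemma 4.3. At least $q$ workers hold no block. If their triples are pairwise disjoint, the gadget is solved. Otherwise two of them share a pile, so the grains designated for these two workers have total size at most $2(1-G)+5G/3=2-G/3$. Their bundles have total size at least $2-O^*(\delta)$, and their stray grains have size $O^*(\delta)$. Hence they hold at least $G/3-O^*(\delta)\ge G/4$ from $D_u$.

(2) By Lemma 4.7, the probes of type $(v,u,\theta_e+\eta/2)$ hold size at least $r$ from $D_u$. Let the workers replace all their designated chores with such grains. The released grains go to these probes. The released blocks go to the keeper, who passes grains of $D_v$ of equal size to the probes. She has enough, since her bundle has size at least $1-O^*(\delta)$, little of it is stray, and all her gadgets' blocks have size at most $1/2$.

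The workers' total surcharge changes by $\theta_eH$, the probes' by $-(\theta_e+\eta/2)H$, and the keeper's not at all. The saving is $\eta H/2$, and Lemma 4.4 applies.

(3) Fix an exact cover. Each worker in the cover takes her base and her three piles. Each other worker takes her base and one block. This partitions the bases, piles, and blocks of the gadget into sets $S_i$ of size $1$, where $S_i$ is designated for worker $i$.

Let $t_i\ge1-O^*(\delta)$ be the size of worker $i$'s bundle without its stray grains. If $t_i<1$, delete base grains from $S_i$ until it has size $t_i$. The sets $S_i$ now have total size $H'=r-O^*(\delta)$. Let $\Delta=H'-H$. We may assume that $\Delta>0$.

We construct an exchange in which worker $i$ replaces her non-stray chores with $S_i$ and grains of $D_u$ of size $t_i-s(S_i)$. The workers then need only size $T-\Delta$ from $D_u$. They give the remaining size $\Delta$ to the probes of type $(u,v,\eta/2-\theta_e)$, who release grains of $D_v$ of size $\Delta$. Lemma 4.7 shows that the probes have these grains.

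Put the released grains and the designated chores counted by $H$ into a pool, which has size $H'$. Every block of the gadget belongs to some $S_i$, so the pool chores outside $\bigcup_iS_i$ are grains of $D_v$. Trade these grains, size for size, for the chores of $\bigcup_iS_i$ that are outside the pool. No holder's surcharge increases in such a trade, because one of the following applies:

- she is the keeper and gives up a block;
- she gives up a grain, and her surcharge is constant on $D_v$;
- she gives up a grain on which her surcharge is 100.

Now distribute the sets $S_i$. The saving is at least $\theta_e\Delta+(\eta/2-\theta_e)\Delta=\eta\Delta/2$. By Lemma 4.4, $\Delta=O^*(\delta)$. ∎

The exact cover in part (3) is used only to exhibit a Pareto improvement. The reduction never needs to compute it.

**Lemma 4.10.** *If no gadget is solved, then the levels $\lambda_v$ are part of a state.*

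*Proof.* Link $e$ has $JKw_e=\mu w_e/r$ gadgets. Let $f_e$ and $g_e$ be the averages of $H/r$ and $T/r$ over these gadgets. By Lemma 4.9, changing them by $O^*(\delta)$ ensures that $f_e\in[0,1]$, $g_e\in[\gamma,1]$, and (S1) holds. We have already proved (S2).

For (S3), we count the chores at $v$ according to their holders.

- The residents of $v$ hold $R_v(1+\delta\lambda_v)-(1+20\delta)\,\mathrm{in}_v+O^*(\delta)$. Here $R_v\delta\lambda_v=\mu\kappa_v\lambda_v+O^*(1/Z)$, for both hubs and relays.
- The other residents hold $\mathrm{out}_v$.
- The keepers of entering links hold between $Jw(v)$ and $Jw(v)(1+kG)$, up to $O^*(\delta)$.
- The workers and all other keepers hold $\mu\sum_{e\text{ entering }v}w_ef_e+\mu\sum_{e\text{ leaving }v}w_eg_e+O^*(\delta)$.
- The probes hold at most $2P$.

Comparing with (2),

$$\bigl|\mu X_v-(1+20\delta)\,\mathrm{in}_v+\mathrm{out}_v\bigr|\le JkG\,w(v)+2P+O^*(1/Z).$$

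We have $JkG=4k\mu\gamma/K\le\mu\gamma/10$ and $2P\le\mu\gamma/20$. Since $w(v)\ge1$, the right side is at most $\frac3{20}\mu\gamma w(v)+O^*(1/Z)$.

By Lemma 4.8(b), $\mathrm{out}_v=O^*(\delta)$ if $v$ is within 19 of the top, and $\mathrm{in}_v=O^*(\delta)$ if $v$ is within 19 of the bottom. These give the two inequalities of (S3). ∎

*Proof of Theorem 2.* Given an EF$k$ and PO allocation, check whether some gadget is solved. If so, convert its exact cover into an $\varepsilon$-equilibrium. Otherwise, compute the levels and apply Lemmas 4.10 and 4.2. Both cases take polynomial time. ∎

## 5 Membership in PPAD

We use the following result of Etessami and Yannakakis [2010, Proposition 2.2]. Consider a family of maps $F$ from a simplex to itself that can be evaluated at rational points in polynomial time and have Lipschitz constant at most exponential in the input length. Given a rational $\zeta>0$ in binary, finding $z$ with $\|F(z)-z\|_\infty\le\zeta$ is in PPAD.

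Scale the costs to integers in $[1,C]$, and set

$$\xi=\frac1{3nm^2},\qquad U=4nC,\qquad \beta=\frac1{4n(m+1)UC^n}.$$

Let $y$ be a fractional allocation. For each agent $i$, lay intervals of lengths $y_{ij}$ end to end from $0$, in nonincreasing order of $c_i(j)$. Let $\psi_i(a)$ be the cost of the chore at position $a$, or $0$ beyond the last interval. Define

$$\Lambda_i(y)=\sum_{t=1}^m\Lambda_{it},\qquad \Lambda_{it}=\frac1\xi\int_{t-\xi}^{t}\psi_i(a)\,da .$$

**Lemma 5.1.** *Given $y$, we can find in polynomial time an allocation $x$ such that $j\in x_i$ only if $y_{ij}>0$, and $\hat c_i(x_i)\le\Lambda_i(y)\le c_i(x_i)$ for all $i$.*

*Proof.* Call the interval $[t-1,t]$ of agent $i$ her slot $t$. The lengths of the overlaps between chores and slots form a fractional matching that covers every chore. It is therefore the average of a distribution over matchings that cover every chore.

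A random such matching uses an edge of weight less than $\xi$, or misses a slot of weight more than $1-\xi$, with probability at most $(nm^2+nm)\xi<1$. So some matching does neither. We find one by a flow computation, and let $x$ be the resulting allocation.

The chore in slot $t$ starts at or before position $t-\xi$, so it costs at least $\Lambda_{it}$. If slot $t$ is unmatched, then $\Lambda_{it}=0$. The chore in slot $t+1$ costs at most $\Lambda_{it}$. Summing over $t$ gives both inequalities. ∎

*Proof of Theorem 3.* For $z$ in the standard simplex in $\mathbb R^n$, let $w_i=z_i+1/U$ and $\pi(j)=\min_iw_ic_i(j)$. Let $y$ divide each chore $j$ among the agents in proportion to $\max\{0,\pi(j)+\beta-w_ic_i(j)\}$. Put

$$Q_i=w_i\Lambda_i(y),\qquad \Sigma=\sum_i(Q_i-Q_{\min}),\qquad F_i(z)=\frac{z_i+Q_i-Q_{\min}}{1+\Sigma}.$$

The normalizing denominators in $y$ are at least $\beta$, and $\Lambda_i$ is $(mC/\xi)$-Lipschitz in the $\ell_1$ norm. Thus $F$ meets the conditions above. Take $z$ with $\|F(z)-z\|_\infty\le\beta/(2U)$.

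Some agent attaining $Q_{\min}$ has $z_i\ge1/U$. This is clear if every coordinate is at least $1/U$. Otherwise all prices are less than $2C/U=1/(2n)$. An agent with $z_i\ge1/n$ then receives nothing in $y$, so she has $Q_i=0$.

For this agent, $z_i\Sigma/(1+\Sigma)=|F_i(z)-z_i|\le\beta/(2U)$. Hence $\Sigma\le\beta$.

Round $y$ to $x$ by Lemma 5.1. Every $j\in x_l$ satisfies $w_lc_l(j)\le w_ic_i(j)+\beta$ for all $i$. Therefore

$$w_i\hat c_i(x_i)\le Q_i\le Q_l+\beta\le w_lc_l(x_l)+\beta\le w_ic_i(x_l)+(m+1)\beta .$$

Since $(m+1)\beta/w_i<1$ and costs are integers, $x$ is EF1.

Next take distinct agents $i_1,\dots,i_t$, with $i_{t+1}=i_1$, and chores $j_a\in x_{i_a}$. Multiplying the inequalities $w_{i_a}c_{i_a}(j_a)\le(1+U\beta)\,w_{i_{a+1}}c_{i_{a+1}}(j_a)$ gives

$$\prod_ac_{i_a}(j_a)\le(1+U\beta)^n\prod_ac_{i_{a+1}}(j_a).$$

Both products are integers at most $C^n$, and $(1+U\beta)^n<1+C^{-n}$. So the first product is at most the second. Thus the difference constraints

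$$\log w'_i-\log w'_l\le\log\bigl(c_l(j)/c_i(j)\bigr)\qquad(j\in x_i,\ l\in\mathcal N)$$

have no negative cycle and are feasible. The allocation $x$ is an equilibrium for the weights $w'$, so it is fPO by Lemma 3.1.

Finally, EF1 can be checked directly and fPO by linear programming, so solutions can be verified in polynomial time. ∎

## 6 Discussion

Unless PPAD can be solved in polynomial time, the algorithms for bivalued chores cannot be extended to all additive costs, or even to instances with 13 distinct costs. Because our hard instances have small integer costs, the same assumption rules out pseudo-polynomial algorithms. It also rules out finding a PO allocation that is EF$k$ up to a factor $1+\varepsilon$ in time polynomial in the input length and $1/\varepsilon$.

We have not located the exact boundary. Two common rates are tractable for arbitrary sizes, while five costs per agent are hard. The cases of two to four costs per agent remain open, including personalized bivalued costs. Our reduction also relies on very small cost differences, so it leaves open whether PO and a constant-factor approximation of EF1 can be achieved in polynomial time.

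## References

- H. Aziz, J. Lindsay, A. Ritossa, and M. Suzuki. 2023. Fair allocation of two types of chores. *AAMAS*.
- S. Barman, S. K. Krishnamurthy, and R. Vaish. 2018. Finding fair and efficient allocations. *EC*.
- S. Boodaghians, B. R. Chaudhury, and R. Mehta. 2022. Polynomial time algorithms to find an approximate competitive equilibrium for chores. *SODA*.
- H. Chandramouleeswaran and P. Nimbhorkar. 2026. Approximate envy-freeness and Pareto optimality beyond additivity. arXiv:2607.18220.
- T. Chen, X. Chen, B. Peng, and M. Yannakakis. 2022. Computational hardness of the Hylland–Zeckhauser scheme. *SODA*.
- A. Deligkas, J. Fearnley, A. Hollender, and T. Melissourgos. 2024. Pure-Circuit: Tight inapproximability for PPAD. *Journal of the ACM*. arXiv:2209.15149.
- S. Ebadian, D. Peters, and N. Shah. 2022. How to fairly allocate easy and difficult chores. *AAMAS*. arXiv:2110.11285.
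- K. Etessami and M. Yannakakis. 2010. On the complexity of Nash equilibria and other fixed points. *SIAM Journal on Computing* 39(6).
- Y. Feng and S. Li. 2024. A note on approximating weighted Nash social welfare with additive valuations. *ICALP*.
- M. R. Garey and D. S. Johnson. 1979. *Computers and Intractability*. W. H. Freeman.
- J. Garg and A. Murhekar. 2021. On fair and efficient allocations of indivisible goods. *AAAI*.
- J. Garg, A. Murhekar, and J. Qin. 2022. Fair and efficient allocations of chores under bivalued preferences. *AAAI*.
- J. Garg, A. Murhekar, and J. Qin. 2024. Weighted EF1 and PO allocations with few types of agents or chores. *IJCAI*.
- Y. Kawase, B. Roy, and M. A. Sanpui. 2026. PPAD-completeness of contiguous envy-free cake cutting with additive valuations. arXiv:2610.19690.
- Q. Liu, S. Ma, Y. Tao, M. Yang, and W. Zheng. 2026. Competitive equilibrium for linear chores is CLS-complete. arXiv:2611.06589.
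- R. Mahara. 2026. Existence of fair and efficient allocation of indivisible chores. *SODA*. arXiv:2507.09544.
- A. Murhekar. 2026. A polynomial-time algorithm for constant-factor EFX allocations of chores. arXiv:2611.21387.
- C. Papadimitriou and B. Peng. 2021. Public goods games in directed networks. *EC*.
- D. B. Shmoys and É. Tardos. 1993. An approximation algorithm for the generalized assignment problem. *Mathematical Programming* 62.
- N. Teh. 2026. Computing fair and efficient indivisible chore allocations with bounded surplus. arXiv:2612.00556.
- T. Tröbst and V. V. Vazirani. 2024. Cardinal-utility matching markets: The quest for envy-freeness, Pareto-optimality, and efficient computability. *EC*.
- X. Wu, C. Zhang, and S. Zhou. 2023. Weighted EF1 allocations for indivisible chores. *EC*.
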